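\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hb}{\mathrm H_{\mathrm b}}
\newcommand{\Cb}{C_{\mathrm b}}
\newcommand{\Nb}{N_{\mathrm b}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
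\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The stable bounded cohomology of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stable continuous bounded cohomology ring of each of the ten families of classical Lie groups, and deduce a bounded counterpart of Borel's theorem on the stable cohomology of arithmetic groups. The ring is free graded-commutative. Besides generators known from ordinary cohomology it has infinitely many others, of odd degree, which arise from the Borel classes by a periodicity of degree two. The proof applies a group completion argument to complexes built from chains of Levi subgroups.
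\end{abstract}

\maketitle

\section{Introduction}

\subsection{The stable value of bounded cohomology}
For a Lie group $G$, let $\HH^\bullet(G)$ and $\Hb^\bullet(G)$ be its continuous and its continuous bounded cohomology with real coefficients \cite{Monod-Book}. Let $G_0<G_1<\cdots$ be a family of classical groups, indexed by real rank. That $\Hb^q(G_r)$ is eventually independent of $r$ was proved by Monod \cite{Monod-Stab} for general linear groups, and by De la Cruz Mengual and Hartnick \cite{DMH} for symplectic, orthogonal and unitary groups over $\R$ and $\C$. Kastenholz and Sroka \cite{KS} obtained linear ranges for some of the latter families. None of these theorems identifies the limit
\[
\Hb^\bullet(G_\infty):=\varprojlim_r \Hb^\bullet(G_r).
\]
(The limit is taken in each degree, and $G_\infty$ is only a symbol.) The purpose of this article is to compute it.

The ordinary limit $\HH^\bullet(G_\infty)$ is known from the cohomology of compact symmetric spaces. It underlies Borel's computation of the stable cohomology of arithmetic groups and of the ranks of the $K$-groups of number fields \cite{Borel}. For $\Hb^\bullet(G_\infty)$ there was a prediction, which motivated \cite{DMH}. This is the \emph{isomorphism conjecture} \cite[Problem A]{Monod-ICM}, according to which the comparison map $\Hb^\bullet(G)\to\HH^\bullet(G)$ is bijective for connected semisimple $G$ with finite center.

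The computations in the literature reach degree four. Degree two is due to Burger and Monod \cite{BM}. Degree three is known for $\SL_n(\R)$ and for the complex classical groups \cite{Monod-Stab,BBI,DM}. Gu, Cheng and Qi \cite{GCQ}, building on \cite{Blatz,BS}, recently proved vanishing in degree four for the complex symplectic and odd complex orthogonal groups. In higher degrees one has lower bounds, such as surjectivity of the comparison map for Hermitian groups \cite{HO}.

\subsection{Main results}
We consider the following families. The integer $d\ge0$ is fixed along a family, and $d\le1$ for $\OO_{2r+d}(\C)$ and $\SO^*(4r+2d)$. In every case $\HH^\bullet(G_\infty)$ is free graded-commutative, with one generator in each degree listed in the second column.
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
G_r & \text{degrees} & \text{condition on }(m,k)\\ \hline
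\GL_r(\C) & 1,3,5,\dots & \text{none}\\
\GL_r(\R),\ \GL_r(\mathbb H) & 1,5,9,\dots & m\text{ odd}\\
\Sp_{2r}(\C),\ \OO_{2r+d}(\C) & 3,7,11,\dots & m+k\text{ even}\\
\UU(r+d,r) & 2,4,6,\dots & k\text{ odd}\\
\Sp_{2r}(\R),\ \SO^*(4r+2d) & 2,6,10,\dots & m\text{ and }k\text{ odd}\\
\OO(r+d,r),\ \Sp(r+d,r) & 4,8,12,\dots & m\text{ and }k\text{ odd}
\end{array}
\end{equation}

\begin{thmx}\label{ThmA}
Let $(G_r)$ be one of the families in \eqref{table}. Then $\Hb^\bullet(G_\infty)$ is the free graded-commutative algebra on
\begin{enumerate}[label=\emph{(\roman*)}]
\item one class $x_i$ of degree $i$ for each $i>1$ in the second column, and
\item one class $y_{m,k}$ of degree $2(m+k)-1$ for each pair of integers $m\ge2$, $k\ge1$ that satisfies the condition in the third column.
\end{enumerate}
The comparison map sends the $x_i$ to the corresponding generators of $\HH^\bullet(G_\infty)$ and annihilates the $y_{m,k}$. The restriction $\Hb^q(G_\infty)\to\Hb^q(G_r)$ is an isomorphism for $q<r$.
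\end{thmx}

For instance, $\Hb^\bullet(\GL_\infty(\C))$ is an exterior algebra with $w-1$ generators in degree $2w-1$ for every $w\ge2$, where the isomorphism conjecture predicts one. In every family the kernel of the stable comparison map is an ideal that is not finitely generated. The first $y_{m,k}$ has degree $5$ or $7$, so Theorem~\ref{ThmA} agrees with the computations quoted above.

Combining Theorem~\ref{ThmA} with Monod's invariance theorems \cite{Monod-SS,Monod-Flat} gives the bounded version of Borel's theorem.

\begin{corx}\label{CorB}
Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $\mathcal O$ be its ring of integers, or of $S$-integers for a finite set $S$ of places.
\begin{enumerate}[label=\emph{(\roman*)}]
\item In degrees less than $n$, the ring $\Hb^\bullet(\SL_n(\mathcal O))$ agrees with the exterior algebra that has, for each $w\ge2$,
\[
r_1\left\lfloor\frac{w-1}{2}\right\rfloor+r_2\,(w-1)
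\]
generators of degree $2w-1$.
\item In degrees less than $n$, the ring $\Hb^\bullet(\Sp_{2n}(\mathcal O))$ agrees with the free graded-commutative algebra that has, for each $j\ge1$, exactly $r_1$ generators of degree $4j-2$ and $r_1(j-1)+r_2(2j-1)$ generators of degree $4j-1$.
\end{enumerate}
\end{corx}

In ordinary cohomology the number of generators of degree $2w-1$ is the rank of $K_{2w-1}(F)$. The number in (i) is the sum of the ranks of $K_3(F),K_5(F),\dots,K_{2w-1}(F)$. For $\SL_n(\Z)$, the stable bounded Poincar\'e series begins
\[
1+t^5+t^7+2t^9+2t^{11}+t^{12}+3t^{13}+\cdots.
\]

\subsection{The Levi complex of a reductive group}
All families are treated at once by means of the following construction. Its terms are defined in Subsection~\ref{ss:levi}.

\begin{con}\label{con:levi}
Let $G$ be a reductive group with Weyl group $W$, and let $\cL(G)$ be the finite poset of Levi subgroups that contain a fixed maximal split torus. For $L\in\cL(G)$ let $A_L$ be the split part of its center. To a chain $L_0\subseteq\dots\subseteq L_k$ we attach the group $L_0/A_{L_k}$. Deleting $L_0$ induces an inclusion of these groups, and deleting $L_k$ induces a quotient map. Deleting another member, or repeating one, induces the identity. Hence
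\[
\cM^k(G):=\Big(\prod_{L_0\subseteq\dots\subseteq L_k}\HH^\bullet(L_0/A_{L_k})\Big)^{W}
\]
is a cosimplicial graded algebra, the \emph{Levi complex} of $G$. Using $L_0$ in place of $L_0/A_{L_k}$ gives a second one, $\widetilde\cM(G)$, with a map $\cM(G)\to\widetilde\cM(G)$. Since $\cL(G)$ has the greatest element $G$, the total cohomology of $\widetilde\cM(G)$ is $\HH^\bullet(G)$.
\end{con}

\begin{thmx}\label{ThmC}
The algebra $\Hb^\bullet(G)$ is isomorphic to the total cohomology of $\cM(G)$. The isomorphism is compatible with restriction to Levi subgroups and with projections onto direct factors. The comparison map is induced by $\cM(G)\to\widetilde\cM(G)$.
\end{thmx}

Theorem~\ref{ThmC} is the analytic input to Theorem~\ref{ThmA}. Its proof rests on a geometric fact: outside a bounded number of balls, a geodesic simplex in a symmetric space is close to a bounded number of parallel sets. Parallel sets already govern the boundedness theorem of Lafont and Wang \cite{LW}. To turn the geometric fact into a norm estimate we use the nerve and support control arguments of Monod \cite{Monod-Flat}, who treated groups over non-Archimedean fields following a strategy of Bucher and Monod \cite{BuM}.

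\subsection{From Levi complexes to stable classes}
The complexes $\cM(G_r)$ grow quickly with $r$, and we do not evaluate them one at a time. The sum of their duals over all $r$ is a simplicial commutative algebra under block sum. Passing to the limit turns it into a simplicial Hopf algebra, whose homology is determined by its indecomposables. On the indecomposables, division by the groups $A_L$ becomes division by a single operator $\delta$ with $\delta^2=0$, given by the scalar matrices. A long exact sequence then produces the classes $y_{m,1},y_{m,2},\dots$ from the Borel class of degree $2m-1$.

Studying all ranks together through derived indecomposables is an idea of Galatius, Kupers and Randal-Williams \cite{GKRW}. The passage to the limit is an algebraic form of the group completion theorem \cite{MS}. The last step has the same form as Connes' periodicity sequence in cyclic homology.

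\begin{rem}
The range $q<r$ has not been optimized, and we give no explicit cocycles. Goncharov \cite{Goncharov} observed that $D(z)\log|z|$, with $D$ the Bloch--Wigner function, satisfies the functional equation of the trilogarithm. This function is bounded and presumably corresponds to $y_{2,1}$. We neither prove nor use this.
\end{rem}

\subsection{Notational conventions}
Cohomology has real coefficients. Bold letters denote tuples of points, and $\diam\bx$ is the diameter of the set of entries of $\bx$. Products of Riemannian manifolds carry the product metric. We write $\Sym$ for the free graded-commutative algebra and $\overline{\Sym}$ for its augmentation ideal. A subscript $\tau$ denotes coinvariants under an involution $\tau$.

\section{Reductive groups and their parallel sets}

\subsection{Levi subgroups}\label{ss:levi}
By a \emph{reductive group} we mean a closed subgroup $G<\GL_\nu(\R)$ that has finitely many components and is stable under transposition. Then $\fg=\fk\oplus\fp$ (skew and symmetric matrices) and $G=K\exp\fp$ with $K=G\cap\OO(\nu)$. The trace form makes $X=G/K$ a simply connected symmetric space of non-positive curvature. Its distance function is therefore convex. We denote its base point by $o$.

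Fix a maximal abelian subspace $\fa\subseteq\fp$, and put $A=\exp\fa$ and $W=N_K(\fa)/Z_K(\fa)$. Let $\cL(G)$ be the set of centralizers in $G$ of subspaces of $\fa$. Such a centralizer is the stabilizer of a decomposition of $\R^\nu$ into joint eigenspaces. So $\cL(G)$ is finite, and each member is the centralizer of a single element. For $L\in\cL(G)$ let $\fa_L\subseteq\fa$ be the space of $L$-fixed vectors in $\fp$, and put $A_L=\exp\fa_L$. The orbit $X_L=Lo$ is closed and convex. We call its translates \emph{parallel sets}, and we call them \emph{proper} if $L\neq G$. The following facts are standard.

\begin{enumerate}[label=(L\arabic*),leftmargin=32pt]
\item\label{L1} Each $L\in\cL(G)$ is reductive and equals $Z_G(\fa_L)$. Its Weyl group $W_L$ is a subgroup of $W$, and $\cL(L)=\{L'\in\cL(G):L'\subseteq L\}$. The group $L$ is the direct product of $A_L$ and a reductive group, which we identify with $L/A_L$. The space $X_L$ splits accordingly, and $\fa_{L/A_L}=0$.
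\item\label{L2} If $k\in K$ conjugates $L'\in\cL(G)$ to $L\in\cL(G)$, then $k\in(K\cap L)N_K(\fa)$.
\item\label{L3} Let $Z\in\fp$, and let $\fu^\pm$ be the sums of the eigenspaces of $\operatorname{ad}Z$ with positive and negative eigenvalues. The orbit $\Ad(G)Z$ equals $\Ad(K)(Z+\fu^+)$. So it is closed, it is homeomorphic to $G/Z_G(Z)$, and it meets $\fp$ in $\Ad(K)Z$. The map $(u^-,u^+)\mapsto\Ad(u^-u^+)Z$ is a $Z_G(Z)$-equivariant homeomorphism from $\exp\fu^-\times\exp\fu^+$ onto an open subset of the orbit.
\end{enumerate}

\begin{defn}
A tuple in $X$ is \emph{decomposable}, or \emph{$G$-decomposable}, if it lies in a proper parallel set.
\end{defn}

Each set $G\cdot X_L^{q+1}$ is closed, since its tuples with first entry $o$ form the set $K\cdot(\{o\}\times X_L^q)$. In particular the decomposable tuples form a closed set.

\subsection{Covering simplices by tubes}
Let $\fb\subseteq\fa$ be the common kernel of a set of restricted roots, and let $L=Z_G(\fb)$. A \emph{$D$-tube} is a $G$-translate of a set
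\[
T(\fb,D):=\exp(\fb)\cdot\big(B(o,D)\cap X_L\big),
\]
where $B(o,D)$ is the closed ball. The \emph{cone} from a point $z$ over a set $T$ is the union of the geodesic segments $[x,z]$ with $x\in T$.

\begin{lem}\label{lem:ball}
For all $D,\eps>0$ there is $D'$ such that every cone over a ball of radius $D$ lies in the $\eps$-neighborhood of a union of at most $2^{\dim\fa}$ $D'$-tubes.
\end{lem}

\begin{proof}
We may assume that the ball is $B(o,D)$ and that the apex is $z=\exp(H)o$ with $H$ dominant. Put $a_t=\exp(tH)$. Let $x\in B(o,D)$, and let $x_t$, $t\in[0,1]$, be the geodesic from $x$ to $z$. By convexity, $d(x_t,a_to)\le D$.

Fix $t$ and a large constant $\Lambda$. Let $\fb$ be the common kernel of the simple roots $\alpha$ with $\alpha(tH)\le\Lambda$, and let $L=Z_G(\fb)$. By the Iwasawa decomposition, $u^{-1}x\in X_L$ for some $u$ in the unipotent group generated by the positive roots that do not vanish on $\fb$, and $u$ lies in a compact set depending only on $D$. All these roots exceed $\Lambda$ on $tH$ and on $H$. So if $\Lambda$ is large in terms of $D$ and $\eps$, then $a_t^{-1}ua_t$ and $a_1^{-1}ua_1$ are so close to $1$ that $u$ moves both $x_t$ and $z$ by less than $\eps/2$.

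Let $x'_t\in X_L$ be the geodesic from $u^{-1}x$ to $z$. Then $d(x'_t,u^{-1}x_t)\le d(z,u^{-1}z)$, so $d(x'_t,x_t)<\eps$. The distance from $tH$ to $\fb$ is bounded in terms of $\Lambda$. Hence $x_t'\in T(\fb,D')$ with $D'$ depending only on $D$ and $\eps$.
\end{proof}

\begin{lem}\label{lem:cone}
There is $m_0=m_0(G)$ with the following property. For all $D,\eps>0$ there is $D'$ such that every cone over a $D$-tube lies in the $\eps$-neighborhood of a union of at most $m_0$ $D'$-tubes.
\end{lem}

\begin{proof}
Let the tube be $T(\fb,D)$ and let $z$ be the apex. For each closed Weyl chamber $c\subseteq\fa$, let $U_c$ be the unipotent group generated by the roots that are positive for $c$. Write $z=u_ca_co$ with $u_c\in U_c$ and $a_c\in A$.

We claim that there is a compact set $\Omega\subset G$, independent of $z$, such that for each $a\in A$ we have $a^{-1}u_ca\in\Omega$ for some $c$. Replacing $z$ by $a^{-1}z$, we may assume $a=1$. The manifold of chambers at infinity is compact, and it is covered by the open cells $U_c\cdot(-c)$. So $z$ lies in a Weyl cone with tip $o$ that is asymptotic to $u\cdot(-c)$, for some $c$ and some $u$ in a fixed compact subset of $U_c$. This cone is within distance $d(o,uo)$ of $u\exp(-c)o$. Therefore $z=u\exp(-H)u'a'o$ with $H\in c$, $a'\in A$ and $u'$ in a fixed compact subset of $U_c$. Then $u_c=u\exp(-H)u'\exp(H)$ is bounded, as claimed.

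Write $u_c=\exp\sum_\beta Y_{c,\beta}$ with $Y_{c,\beta}$ in the root space of $\beta$. Let $x=\exp(H)y$ be a point of the tube, where $H\in\fb$ and $d(y,o)\le D$. By the claim there is $c$ with $e^{-\beta(H)}|Y_{c,\beta}|\le C$ for all $\beta$, where $C=C(G)$. For a small $\eta>0$ put
\[
\Theta=\{\beta:e^{-\beta(H)}|Y_{c,\beta}|\ge\eta\}.
\]
The number of pairs $(c,\Theta)$ is bounded in terms of $G$. It thus suffices to treat the points $x$ that belong to one pair. Set
\[
\fb_1=\fb\cap\bigcap_{\beta\in\Theta}\ker\beta,\qquad L=Z_G(\fb_1),\qquad g=u_c\exp\Big(-\sum_{\beta\in\Theta}Y_{c,\beta}\Big).
\]
Both $x$ and $g^{-1}z$ lie in $X_L$. The element $\exp(-H)g\exp(H)$ is within $O(\eta)$ of $1$. So $d(gx,x)<\eps/2$ once $\eta$ is small in terms of $D$ and $\eps$. By convexity, $[x,z]$ is then within $\eps/2$ of $g[x,g^{-1}z]$.

For $\beta\in\Theta$, the number $\beta(H)$ is confined to an interval of length $\log(C/\eta)$. Hence all our points $x$ lie in $\exp(\fb_1)B$ for a single ball $B\subset X_L$, whose radius depends only on $D$ and $\eps$. The group $\exp\fb_1$ translates a Euclidean factor of $X_L$. So the cone from $g^{-1}z$ over $\exp(\fb_1)B$ lies in the $\exp(\fb_1)$-orbit of the cone over $B$. Now apply Lemma~\ref{lem:ball} to $L$ and $\eps/2$. The tubes of $L$ are tubes of $G$, and they are invariant under $\exp\fb_1$.
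\end{proof}

The \emph{straight simplex} with vertices $y_0,\dots,y_q$ is defined inductively as the geodesic cone from $y_q$ over the straight simplex with vertices $y_0,\dots,y_{q-1}$. The cone over an $\eps$-neighborhood lies in the $\eps$-neighborhood of the cone. So induction on $q$ gives:

\begin{cor}\label{cor:cover}
For all $q$ and $\eps>0$ there is $D$ such that every straight $q$-simplex lies in the $\eps$-neighborhood of a union of at most $m_0^q$ $D$-tubes.\qed
\end{cor}

It will be essential that the number of tubes does not depend on $\eps$.

\subsection{Nearby parallel sets}
The next lemma says that a tuple determines the smallest parallel set containing it, up to symmetries of the tuple, in a way that is stable under perturbation. No bound on diameters is assumed.

\begin{lem}\label{lem:rigid}
Let $L,L'\in\cL(G)$ with $\dim\fa_{L'}\ge\dim\fa_L$. Let $\bx^n\in X_L^{q+1}$, $\by^n\in X_{L'}^{q+1}$ and $g_n\in G$ satisfy $d(\bx^n,g_n\by^n)\to0$. Assume that the $\bx^n$ stay a definite distance away from the $L$-decomposable tuples. Then there are $w\in N_K(\fa)$ with $wL'w^{-1}=L$ and $l_n\in L$ with $\liminf d(\bx^n,l_nw\by^n)=0$.
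\end{lem}

\begin{proof}
Limits are taken along a free ultrafilter. Translating by $L$ and $L'$, we may assume $x^n_0=y^n_0=o$, so that $g_n\to k\in K$. Write $x^n_i=v_{i,n}o$ with $v_{i,n}\in L$ and $v_{0,n}=1$.

Call a sequence $(Z_n)$ in $\fg$ \emph{symmetric} (resp.\ \emph{skew}) if, for every $i$, the sequence $\Ad(v_{i,n}^{-1})Z_n$ has a limit $Z^{(i)}$ in $\fp$ (resp.\ in $\fk$). Since $\tr\big((Z^{(i)})^2\big)$ does not depend on $i$,
\begin{equation}\label{eq:zero}
Z^{(0)}=0\quad\Longrightarrow\quad Z^{(i)}=0\ \text{ for all }i.
\end{equation}
The limits $Z^{(0)}$ form subspaces $\fp_\infty\subseteq\fp$ and $\fk_\infty\subseteq\fk$, whose sum is a Lie subalgebra. Constant sequences in $\fa_L$ are symmetric. So is $\Ad(g_n)H$ for $H\in\fa_{L'}$, because $v_{i,n}^{-1}g_nv'_{i,n}$ converges to an element of $K$ when $y_i^n=v'_{i,n}o$ with $v'_{i,n}\in L'$. Thus $\fp_\infty$ contains $\fa_L$ and $\Ad(k)\fa_{L'}$.

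\emph{Step 1: $\fa_L$ is maximal abelian in $\fp_\infty$.} Let $(Z_n)$ be symmetric with limit $Z\in\fl$. The orthogonal projection $\fg\to\fl$ commutes with $\Ad(L)$ and preserves $\fp$, so we may assume $Z_n\in\fl$. Put $L''=Z_L(Z)$. Since $\fl=\fl''+[\fl,Z]$, we can write $Z_n=\Ad(b_n)Z''_n$ with $b_n\to1$ in $L$ and $Z_n''\to Z$ in $\fl''$.

Let $f$ be the holomorphic function that equals $\lambda$ near each eigenvalue $\lambda$ of $Z$. The matrix $Z''_n$ preserves the eigenspaces of $Z$, so eventually $f(Z_n'')=Z$. The matrix $Z^{(i)}$ is symmetric with the same eigenvalues as $Z$, so $f(Z^{(i)})=Z^{(i)}$. Therefore
\[
\Ad(v_{i,n}^{-1}b_n)Z=f\big(\Ad(v_{i,n}^{-1})Z_n\big)\longrightarrow Z^{(i)}\in\fp.
\]
By \ref{L3} for $L$, the cosets $v_{i,n}^{-1}b_nL''$ converge to a coset that meets $K$. Hence $d(x_i^n,b_nL''o)\to0$ for all $i$. As $L''$ is conjugate under $K\cap L$ to a member of $\cL(L)$, the hypothesis forces $L''=L$. This means $Z\in\fa_L$.

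\emph{Step 2: matching the Levi subgroups.} Maximal abelian subspaces of $\fp_\infty$ are conjugate under the group generated by $\exp\fk_\infty$. So there is $\kappa$ in this group with $\Ad(\kappa k)\fa_{L'}\subseteq\fa_L$, and equality holds by dimension. By \ref{L2}, $\kappa k\in Lw$ with $w$ as in the statement. Exponentiating skew sequences gives elements $\kappa_n\to\kappa$ with $d(\kappa_n\bx^n,\bx^n)\to0$. Put $\gamma_n=\kappa_ng_n(\kappa k)^{-1}$ and $\bz^n=\kappa k\by^n\in X_L^{q+1}$. Then $\gamma_n\to1$ and $d(\bx^n,\gamma_n\bz^n)\to0$.

\emph{Step 3: moving $\gamma_n$ into $L$.} Choose $H\in\fa$ with $L=Z_G(H)$. The sequence $\Ad(\gamma_n)H-H$ is symmetric with limit $0$. By \eqref{eq:zero}, $\Ad(v_{i,n}^{-1}\gamma_n)H\to H$ for all $i$. By \ref{L3} we can write $\gamma_n=u_n^-u_n^+l_n'$ with $l'_n\in L$, and $v_{i,n}^{-1}u_n^\pm v_{i,n}\to1$. So the displacement of $\bx^n$ under $u_n^-u_n^+$ tends to $0$, and $d(\bx^n,l'_n\bz^n)\to0$.
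\end{proof}

\section{Cuspidal cochains and the Levi complex}

\subsection{Statement of the main result}
For a closed $G$-invariant set $Y\subseteq X^{q+1}$, let $\cB(Y)$ be the space of $G$-invariant Borel functions $f\colon Y\to\R$ such that
\[
\|f\|_t:=\sup\{|f(\bx)|:\diam\bx\le t\}
\]
is finite for every $t$. These are functions, not classes modulo null sets. Put $C^q(G)=\cB(X^{q+1})$, with the homogeneous differential $\mathrm d$, and let $\Cb(G)\subseteq C(G)$ be the subcomplex of bounded cochains.

Let $\mu_x$, $x\in X$, be an equivariant family of probability measures with smooth compactly supported densities. Evaluating cochains on measures by integration, we set
\begin{equation}\label{eq:S0}
\begin{aligned}
S_0c(x_0,\dots,x_q)&=c(\mu_{x_0},\dots,\mu_{x_q}),\\
h_0c(x_0,\dots,x_{q-1})&=\sum_i(-1)^ic(\mu_{x_0},\dots,\mu_{x_i},x_i,\dots,x_{q-1}).
\end{aligned}
\end{equation}
Then $1-S_0=\mathrm dh_0+h_0\mathrm d$, the cochain $S_0c$ is smooth, and $h_0$ preserves continuity and smoothness. So Borel, continuous and smooth cochains have the same cohomology. Since the action on $X$ is proper, $C(G)$ computes $\HH^\bullet(G)$ and $\Cb(G)$ computes $\Hb^\bullet(G)$; see \cite{Guichardet} and \cite[\S7.4]{Monod-Book}.

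\begin{defn}
A cochain is \emph{cuspidal} if it vanishes on all decomposable tuples. We write $N(G)\subseteq C(G)$ and $\Nb(G)\subseteq\Cb(G)$ for the subcomplexes of cuspidal cochains.
\end{defn}

\begin{thm}\label{thm:cusp}
If $\fa_G=0$, then the inclusion $\Nb(G)\to N(G)$ is a quasi-isomorphism.
\end{thm}

The proof composes two operators that are homotopic to the identity. A smoothing operator makes a cuspidal cochain small near the decomposable tuples. A subdivision operator replaces an arbitrary tuple by boundedly many tuples, each of which has bounded diameter or is nearly decomposable. After constructing them we prove Theorem~\ref{thm:cusp} and deduce Theorem~\ref{ThmC}.

\subsection{Smoothing cuspidal cochains}
The operator $S_0$ does not preserve cuspidality. We obtain a substitute by induction over Levi subgroups.

\begin{defn}
A family of functions is \emph{tame} if it is uniformly bounded and uniformly equicontinuous. Let $T$ be a linear map between subspaces of finite sums of spaces $\cB(Y)$, possibly for different groups. It is \emph{controlled} if there is $C$ with $\|Tf\|_t\le C\|f\|_{t+C}$ for all $f$ and $t$. A controlled map is \emph{regular} if it takes tame families to tame families, and \emph{smoothing} if it takes uniformly bounded families to tame families.
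\end{defn}

The regular maps form an additive category in which the smoothing maps are an ideal. Call a complex \emph{smoothable} if it is contractible in the quotient category. This means that $1-\mathrm dh-h\mathrm d$ is smoothing for some regular $h$. By \eqref{eq:S0}, $C(G)$ is smoothable.

A short exact sequence of complexes that is split in each degree by regular maps gives an exact triangle in the homotopy category of the quotient. So if two of its terms are smoothable, then so is the third.

\begin{lem}\label{lem:ext}
The restriction $C^q(G)\to\cB(Y)$ has a regular right inverse.
\end{lem}

\begin{proof}
Assume $Y\neq\emptyset$ and put $t(\bx)=d(\bx,Y)$. The metric space $X^{q+1}/G$ is proper, so there is a Borel nearest point map $p$ from it to $Y/G$. For $\bx\notin Y$, define the extension of $f$ at $\bx$ to be $\max(0,1-t(\bx))$ times the mean of $f\circ p$ over the ball of radius $t(\bx)$ about $\bx$ in $X^{q+1}$.

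This mean involves only values of $f$ within distance $3t(\bx)$ of $\bx$. So the operator is controlled, and near $Y$ the oscillation of the extension is governed by $\|f\|_\infty$ and the modulus of continuity of $f$. On each set $\{t\ge t_0\}$ with $t_0>0$, the extension is Lipschitz with a constant depending only on $t_0$ and $\|f\|_\infty$, because $X^{q+1}$ is homogeneous. Hence the operator is regular.
\end{proof}

In each degree $q$, let $Y_j=Y_j(G)$ be the union of the sets $G\cdot X_L^{q+1}$ with $\dim\fa_L\ge j$. These sets are stable under deleting entries, so $\cB(Y_j)$ is a complex.

\begin{prop}\label{prop:strata}
Restriction to the spaces $X_L$ identifies the kernel in an exact sequence of complexes
\[
0\to\Big(\bigoplus_{\dim\fa_L=j}N(L)\Big)^W\to\cB(Y_j)\to\cB(Y_{j+1})\to0,
\]
which is split in each degree in the category of regular maps. In particular, the corresponding sequence of bounded functions is exact too.
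\end{prop}

\begin{proof}
By Lemma~\ref{lem:ext}, it suffices to show that restriction from the kernel to the left-hand term has a regular inverse. It is clearly injective. Let $(f_L)$ belong to the left-hand term, and put $f_L=0$ if $\dim\fa_L>j$. We want to define $f$ on $Y_j$ by $f(g\bx)=f_L(\bx)$ for $\bx\in X_L^{q+1}$.

Suppose that $\bx=g\by$ with $\by\in X_{L'}^{q+1}$ and that $f_L(\bx)\ne0$. Then $\dim\fa_L=j$ and $\bx$ is not $L$-decomposable. Apply Lemma~\ref{lem:rigid} to constant sequences. As $L$-orbits are closed, it gives $\bx\in Lw\by$, so $f_L(\bx)=f_{L'}(\by)$. Thus $f$ is well defined and vanishes on $Y_{j+1}$. It is Borel by Souslin's theorem, since its pullback to each $G\times X_L^{q+1}$ is Borel. The map $(f_L)\mapsto f$ is clearly controlled.

Suppose that it is not regular. Then there are a tame sequence $(f^n_L)$, a number $\eta>0$, and tuples $\bx^n\in X_L^{q+1}$, $\by^n\in X_{L'}^{q+1}$ with $d(\bx^n,g_n\by^n)\to0$ and
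\[
|f_L^n(\bx^n)-f^n_{L'}(\by^n)|\ge2\eta .
\]
After passing to a subsequence and exchanging the roles if necessary, $|f^n_L(\bx^n)|\ge\eta$. So $\dim\fa_L=j$, and by equicontinuity the $\bx^n$ stay away from the $L$-decomposable tuples. Take $w$ and $l_n$ from Lemma~\ref{lem:rigid}. Since $f^n_{L'}(\by^n)=f^n_L(l_nw\by^n)$, we contradict equicontinuity.
\end{proof}

\begin{cor}\label{cor:smooth}
For every reductive group $G$, the complex $N(G)$ is smoothable.
\end{cor}

\begin{proof}
We use induction on $|\cL(G)|$, so we assume the statement for all $L\neq G$. By Proposition~\ref{prop:strata} and descending induction on $j$, the complex $\cB(Y_j)$ is smoothable for $j>\dim\fa_G$. For $j=\dim\fa_G$, the first two terms of the sequence are $N(G)$ and $C(G)$.
\end{proof}

\subsection{The subdivision operator}
Given $\eps,D>0$, call a tuple $\by$ \emph{$(\eps,D)$-small for $\bx$} if
\begin{itemize}
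\item $\diam\by<\frac12\diam\bx+1$, and
\item either $\diam\by<D$, or $\by$ lies in the open $\eps$-neighborhood of a proper parallel set.
\end{itemize}
This is an open, $G$-invariant condition. We write $[\bx]$ for the closed convex hull of $\bx$. It has the same diameter as $\bx$.

\begin{prop}\label{prop:subdiv}
Assume $\fa_G=0$. There are constants $b_q$ such that for every $\eps>0$ there exist numbers $D_q$, a cochain map $\Phi\colon C(G)\to C(G)$ and a homotopy $h$ from $\Phi$ to the identity with the following properties, for all $\bx\in X^{q+1}$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The functional $c\mapsto\Phi c(\bx)$ is a signed sum of at most $b_q$ evaluations at tuples in $[\bx]$ that are $(\eps,D_q)$-small for $\bx$.
\item The functional $c\mapsto hc(\bx)$ is a signed sum of evaluations at tuples in $[\bx]$, whose number is bounded in terms of $q$.
\end{enumerate}
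In particular, $\Phi$ and $h$ are controlled and preserve $N(G)$.
\end{prop}

\begin{proof}
Call an open convex subset of $X$ \emph{good} for $\bx\in X^{q+1}$ if all tuples in it are $(\eps,D_q)$-small for $\bx$. Every small tuple lies in a good set, namely a thin neighborhood of its convex hull.

We choose an increasing sequence $D_q$ such that every straight $q$-simplex in $[\bx]$ is covered by at most $(4qm_0)^q$ good sets. This is possible for the following reason. Since $\fa_G=0$, a tube is a ball or lies in a proper parallel set. So Corollary~\ref{cor:cover} provides $m_0^q$ open convex sets that ensure the second smallness condition. The simplex is also the image of $[0,1]^q$ under a map that is $(\diam\bx)$-Lipschitz in each coordinate. So it is covered by $(4q)^q$ open balls of radius $\frac14\diam\bx+\frac12$. Now intersect the two covers.

Let $\mathbb W_q$ be the countable set of formal expressions built from the letters $0,\dots,q$ by one binary operation. We evaluate such a word at $\bx$ by reading $i$ as $x_i$ and the operation as the midpoint. Evaluation is continuous and equivariant in $\bx$, and the values are dense in $[\bx]$. We construct integral chains $\phi_q(\bx)\in\Z[\mathbb W_q^{q+1}]$, invariant and Borel in $\bx$, such that
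\[
\partial\phi_q(\bx)=z:=\sum_i(-1)^i\phi_{q-1}(x_0,\dots,\widehat{x_i},\dots,x_q),
\]
where the letters in the $i$-th summand are renamed so as to omit $i$. We require that $\phi_q(\bx)$ has $\ell^1$-norm at most $b_q$ and that its simplices evaluate to small tuples. Start with $\phi_0=(0)$.

By induction, $z$ is a reduced cycle of norm at most $(q+1)b_{q-1}$, and its simplices are small for $\bx$. Let $\cU$ consist of a good set around each simplex of $z$, together with a cover as above of the straight cone from $x_0$ over each of them. Then $|\cU|$ is bounded in terms of $q$ and $G$. Let $Z(\cU)$ be the chain complex spanned by the tuples of words that evaluate into a single member of $\cU$.

Straightening maps $Z(\cU)$ to the singular complex of $[\bx]\cap\bigcup\cU$, and this map is a quasi-isomorphism by Mayer--Vietoris. Indeed, an intersection of members of $\cU$ meets $[\bx]$ in a convex, relatively open set. This set is non-empty exactly when it contains the value of a word, and in that case both corresponding complexes have the homology of a point. The straightening of $z$ bounds its cone. Hence $z$ bounds in $Z(\cU)$.

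Say that two words have the same pattern if their values lie in the same members of $\cU$. Let $F$ consist of the words occurring in $z$ and one word of each pattern. A pattern-preserving retraction $\mathbb W_q\to F$ shows that $z$ bounds in the part of $Z(\cU)$ with vertices in $F$. The size of $F$ and the norm of $z$ are bounded in terms of $q$ and $G$. So only finitely many such filling problems occur up to isomorphism, and $z$ has a filling of norm at most some $b_q$ that is independent of $\eps$ and $\bx$.

Let $\phi_q(\bx)$ be the first chain with the required properties in a fixed enumeration of $\Z[\mathbb W_q^{q+1}]$. This choice is invariant and Borel. Define $\Phi c(\bx)$ by evaluating $c$ on $\phi_q(\bx)$. To define $h$, use in the same way the chain $\psi_q(\bx)$ obtained by coning the cycle
\[
(0,\dots,q)-\phi_q(\bx)-\sum_i(-1)^i\psi_{q-1}(x_0,\dots,\widehat{x_i},\dots,x_q)
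\]
from the letter $0$. The last assertion holds because parallel sets are closed and convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Fix $q$. We show that $N/\Nb$ has no cohomology in degree $q$. By Corollary~\ref{cor:smooth} there is a smoothing cochain map $S\colon N\to N$ with a controlled homotopy to the identity. The functions $Sc$ with $\|c\|_\infty\le1$ form a tame family and vanish on decomposable tuples. So there is $\eps>0$ such that
\[
|Sc(\by)|\le\frac{\|c\|_\infty}{2b_p}\qquad(c\in\Nb^p,\ p\le q+1)
\]
whenever $\by$ lies in the $\eps$-neighborhood of a proper parallel set. Take $\Phi$ for this $\eps$. The map $1-\Phi S$ is null-homotopic on $N/\Nb$. It therefore suffices to prove that it is bijective on $N^p/\Nb^p$ for $p\le q+1$.

Let $C$ be a control constant for $S$ in degree $p$, and let $t\ge\max(D_p+C,\,2C+4)$. Let $\chi$ be multiplication by the indicator function of $\{\diam>t\}$. It induces the identity on $N^p/\Nb^p$, so we may replace $\Phi S$ by $E=\chi\Phi S\chi$.

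The cochain $S\chi c$ vanishes on tuples of diameter less than $D_p$. By Proposition~\ref{prop:subdiv}(i), $\|Ec\|_\infty\le\frac12\|c\|_\infty$, so $1-E$ is invertible on $\Nb^p$. Moreover, $Ec(\bx)$ is zero if $\diam\bx\le t$. Otherwise it depends only on the values of $c$ on tuples of diameter at most $\frac12\diam\bx+1+C\le\diam\bx-1$. So $\sum_jE^jc$ is a finite sum on each set of bounded diameter, and $1-E$ is invertible on $N^p$ as well.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmC}}
For $\mathsf F\in\{C,\Cb\}$, define $\cM(G;\mathsf F)$ and $\widetilde\cM(G;\mathsf F)$ as in Construction~\ref{con:levi}, with $\mathsf F$ in place of $\HH^\bullet$. Their total complexes are differential graded algebras under the Alexander--Whitney product. Consider the multiplicative maps
\begin{equation}\label{eq:zigzag}
\Cb(G)\longrightarrow\Tot\widetilde\cM(G;\Cb)\longleftarrow\Tot\cM(G;\Cb)\longrightarrow\Tot\cM(G;C).
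\end{equation}
The first is a quasi-isomorphism because $\cL(G)$ has a greatest element. The second is one because dividing by a closed normal amenable subgroup does not change bounded cohomology \cite[Cor.~8.5.2]{Monod-Book}.

For the third map we pass to normalized complexes, which involve only strict chains, and filter by $\dim\fa_{L_k}$. Put
\[
\cT(G;\mathsf F)=\Tot\prod_{L_0\subsetneq\dots\subsetneq L_k=G}\mathsf F(L_0),
\]
where the differential does not delete $L_k$. The associated graded complex is $\big(\prod_L\cT(L/A_L;\mathsf F)\big)^W$. The group $W_L$ is normal in the stabilizer of $L$, and taking invariants under a finite group is exact. So it suffices to prove that $\cT(G;\Cb)^W\to\cT(G;C)^W$ is a quasi-isomorphism when $\fa_G=0$.

Filter each $C(L_0)$ by the condition of vanishing on $Y_j(L_0)$. By Proposition~\ref{prop:strata}, the $j$-th quotient consists of the $W_{L_0}$-invariants in the sum of the $N(L)$ with $L\subseteq L_0$ and $\dim\fa_L=j$. The group $W_{L_0}$ fixes every chain that starts with $L_0$. Hence the $j$-th quotient of $\cT(G;C)^W$ is
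\[
\Big(\bigoplus_{\dim\fa_L=j}N(L)\otimes I(L)\Big)^W,
\]
where $I(L)$ is the complex of real functions on the chains $L\subseteq L_0\subsetneq\dots\subsetneq L_k=G$. Up to a shift, $I(L)$ is the augmented cochain complex of the poset $\{L':L\subseteq L'\subsetneq G\}$. For $L\ne G$ this poset has a least element, so $I(L)$ is acyclic. It follows that $N(G)\to\cT(G;C)^W$ is a quasi-isomorphism. The same argument applies to $\Nb(G)\to\cT(G;\Cb)^W$. Theorem~\ref{thm:cusp} now shows that the third map in \eqref{eq:zigzag} is a quasi-isomorphism.

Finally, the normalized smooth cochains form a quasi-isomorphic subalgebra of $C$. By van Est's theorem \cite{Guichardet}, differentiation along the diagonal is a multiplicative quasi-isomorphism from them to the invariant forms on the symmetric space. Invariant forms are closed, so they constitute the algebra $\HH^\bullet$. Both maps are natural for the homomorphisms of Construction~\ref{con:levi}. Hence $\Tot\cM(G;C)$ and $\Tot\cM(G)$ have the same cohomology algebra.

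All maps used commute with restriction to Levi subgroups and with projections onto direct factors. They also commute with the maps to $\Tot\widetilde\cM(G;C)\simeq C(G)$, which identifies the comparison map.\qed

\section{The group completion argument}

\subsection{The Levi complexes of a classical family}
We call a family in \eqref{table} \emph{linear} if $G_r=\GL_r=\GL_r(\K)$ with $\K\in\{\R,\C,\mathbb H\}$, and \emph{formed} otherwise. In the formed case, $G_r$ preserves the orthogonal sum of $r$ hyperbolic planes and a fixed anisotropic space of dimension $d$ over $\K$ (with $d=0$ for $\Sp_{2r}$). The form is sesquilinear for an involution $\iota$ of $\K$. Exchanging two dual isotropic subspaces induces on their general linear group the automorphism $\tau(g)=(\iota(g)^\top)^{-1}$. In all cases we take $\fa$ to be real and diagonal.

For a reductive group let $\HH_\bullet(G)=(\bigwedge^\bullet\fp)_K$ be the dual of $\HH^\bullet(G)$. We use two consequences of the known cohomology of the compact dual symmetric spaces \cite{Borel,MT}.
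\begin{enumerate}[label=(H\arabic*),leftmargin=34pt]
\item\label{H1} The algebra $\HH^\bullet(G_\infty)$ is as described in \eqref{table}. For a formed family, restriction to the family with $d=0$ is an isomorphism in the limit.
\item\label{H2} The relative groups $\HH_q(G_r,G_{r-1})$ vanish for $q<r$.
\end{enumerate}

Let $M_k(r)$ and $\widetilde M_k(r)$ be the duals of the finite-dimensional algebras $\cM^k(G_r)$ and $\widetilde\cM^k(G_r)$. Put
\[
M=\bigoplus_{r\ge0}M(r),\qquad\widetilde M=\bigoplus_{r\ge0}\widetilde M(r).
\]
These are simplicial coalgebras with three gradings: the rank $r$, the simplicial degree $k$, and the internal degree $j$ coming from $\HH_j$. We write $\pi_k$ for simplicial homology and call $k+j$ the total degree. By Theorem~\ref{ThmC}, $\pi_\bullet M(r)$ is dual to $\Hb^\bullet(G_r)$. Moreover $\pi_\bullet\widetilde M(r)=\HH_\bullet(G_r)$ is concentrated in simplicial degree $0$.

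The Levi subgroups of $\GL_r$ correspond to the partitions of $\{1,\dots,r\}$, and $W$ is the symmetric group. In the formed case they correspond to the partitions of $\{0,\pm1,\dots,\pm r\}$ that are invariant under the sign change and in which only the block of $0$ is its own opposite, and $W$ is the group of signed permutations. Such a Levi subgroup has a factor $G_m$ for the block of $0$ and a factor $\GL_n$ for each pair of opposite blocks. In both cases $A_L$ consists of the positive scalars in the general linear factors.

\begin{con}
Put
\[
V_0=\bigoplus_{n\ge1}\HH_\bullet(\GL_n),\qquad V_{k+1}=\overline{\Sym}(V_k).
\]
The rank $n$ part of $V_k$ is the space of coinvariants, under the symmetric group, of the sum of the $\HH_\bullet(L_0)$ over all chains $L_0\subseteq\dots\subseteq L_k=\GL_n$. Let $\delta$ be exterior multiplication by the identity matrix in $\fp$. It raises the internal degree by one. The splitting $L_0=(L_0/A_{\GL_n})\times A_{\GL_n}$ shows that
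\begin{equation}\label{eq:exact}
\ker\delta=\operatorname{im}\delta\quad\text{on }V_k,
\end{equation}
and that $V_k/\delta:=V_k/\delta V_k$ is obtained by replacing each $L_0$ by $L_0/A_{\GL_n}$. The involution $\tau$ acts on $V_k$, and $\tau\delta=-\delta\tau$.
\end{con}

\begin{lem}\label{lem:formula}
For a linear family, $\widetilde M_k=\Sym(V_k)$ and $M_k=\Sym(V_k/\delta)$. For a formed family, with $P=\bigoplus_{r\ge0}\HH_\bullet(G_r)$,
\begin{align*}
\widetilde M_k&=\Sym\big((V_k)_\tau\big)\otimes\Sym\big((V_{k-1})_\tau\oplus\dots\oplus(V_0)_\tau\big)\otimes P,\\
M_k&=\Sym\big((V_k/\delta)_\tau\big)\otimes\Sym\big((V_{k-1})_\tau\oplus\dots\oplus(V_0)_\tau\big)\otimes P.
\end{align*}
\end{lem}

\begin{proof}
Decompose a chain along the blocks of $L_k$ and apply the K\"unneth formula. Each general linear factor of $L_k$ contributes $V_k$, or $V_k/\delta$ after division by its scalars. In the formed case, for $i<k$, each general linear factor of $L_i$ that is absorbed by the block of $0$ in $L_{i+1}$ contributes $V_i$. The block of $0$ in $L_0$ contributes $P$. The group $W$ permutes the contributions of each kind, which gives the symmetric powers. In the formed case it also exchanges opposite blocks, which gives the $\tau$-coinvariants.
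\end{proof}

Disjoint union of partitions (merging the blocks of $0$) and block sum of matrices commute with all faces and degeneracies. For linear families and for $d=0$, they make $M$ and $\widetilde M$ simplicial graded-commutative algebras, with the evident product in Lemma~\ref{lem:formula}. The product is dual to a restriction map, so these are simplicial bialgebras. For $d>0$ we obtain modules over the algebras for $d=0$.

Let $\sigma$ be the element of rank one and degree zero given by the Levi subgroup $\GL_1$, and use the same letter for its degeneracies. By Lemma~\ref{lem:formula}, multiplication by $\sigma$ is injective. The inclusion $G_r\to G_{r+1}$ factors through the Levi subgroup $\GL_1\times G_r$, which has the same Levi complex as $G_r$. So by Theorem~\ref{ThmC}, multiplication by $\sigma$ is dual to restriction.

\subsection{The stable range}

\begin{prop}\label{prop:range}
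The restriction $\Hb^q(G_{r+1})\to\Hb^q(G_r)$ is bijective for $q<r$.
\end{prop}

\begin{proof}
Call a simplicial vector space with our gradings \emph{high} if, for every $n$, its homology in rank $n$ lies in total degrees $\ge n$. This property passes to tensor products, coinvariants under finite groups, extensions, and quotients by high subspaces. By \ref{H2}, $\widetilde M/\sigma\widetilde M$ is high. We must show that $M/\sigma M$ is high.

Filter both by the number $r-\dim\fa_{L_k}$, which is additive under products and vanishes on $\sigma$. In the associated graded space the last face is zero unless $L_{k-1}=L_k$, so the blocks of $L_k$ do not interact. For the linear family, let $J$ and $\widetilde J$ be the quotients of the positive rank parts of $M/\sigma M$ and $\widetilde M/\sigma\widetilde M$ by the chains whose last member is not the whole group. For a formed family, define $J'$ in the same way, including rank zero. Here $M$ and $\widetilde M$ give the same result, because $A_{G_n}=1$. The associated graded spaces are
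\[
\begin{array}{l|ll}
 & \widetilde M/\sigma\widetilde M & M/\sigma M\\ \hline
\text{linear} & \Sym(\widetilde J) & \Sym(J)\\
\text{formed} & \Sym(\widetilde J_\tau)\otimes J' & \Sym(J_\tau)\otimes J'.
\end{array}
\]

In the linear case, $\widetilde J(n)$ is the top quotient of the rank $n$ part of $\widetilde M/\sigma\widetilde M$. All other graded pieces are built from the $\widetilde J(m)$ with $m<n$. By induction on $n$, $\widetilde J$ is high. The same induction in the formed case then shows that $J'$ is high. Finally, $J$ is a direct summand of $\widetilde J$, because $A_{\GL_n}$ is a direct factor of $\GL_n$. So $J$ is high, and hence so is $M/\sigma M$.
\end{proof}

\subsection{Passing to the limit}
Let $O$ be the internal degree zero part of $M$, taken for $d=0$ in the formed case. It is also the degree zero part of $\widetilde M$. The algebra $O_k$ is a polynomial ring, and its monomials are the $W$-orbits of chains. The nerve of $\cL(G_r)$ is contractible, so $\R[\sigma]\to O$ is a weak equivalence of simplicial algebras. Let $O$ act on $\R$ through the counit, which sends every chain to $1$. Put
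\[
M^\infty=M\otimes_O\R,\qquad\widetilde M^\infty=\widetilde M\otimes_O\R .
\]

\begin{lem}\label{lem:limit}
The maps $M(r)\to M^\infty$ induce an isomorphism of coalgebras $\varinjlim_r\pi_\bullet M(r)\cong\pi_\bullet M^\infty$. The same holds for $\widetilde M$.
\end{lem}

\begin{proof}
The colimit is the homology of $M/(\sigma-1)M=M\otimes_{\R[\sigma]}\R$. Consider the map of bar constructions
\[
M_k\otimes\R[\sigma]^{\otimes p}\longrightarrow M_k\otimes O_k^{\otimes p}.
\]
It is a weak equivalence for each fixed $p$, hence on total complexes. For fixed $k$, the two sides compute $\Tor^{\R[\sigma]}_\bullet(M_k,\R)$ and $\Tor^{O_k}_\bullet(M_k,\R)$. It remains to see that the higher $\Tor$ groups vanish.

By Lemma~\ref{lem:formula}, $M_k$ is free over $\R[\sigma]$, and each symmetric algebra in that lemma is free over its degree zero part. The remaining factor $P$ is a rank-graded module over the remaining factor $\R[\rho]$ of $O_k$, where $\rho$ has rank one. So $\rho-1$ is injective on $P$, as required. The proof for $\widetilde M$ is identical.
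\end{proof}

To obtain $M^\infty_k$ and $\widetilde M^\infty_k$ from Lemma~\ref{lem:formula}, discard the generators of internal degree zero and replace $P$ by $\varinjlim\HH_\bullet(G_r)$. By \ref{H1}, the inclusion of the family with $d=0$ induces isomorphisms on these simplicial coalgebras. We therefore assume $d=0$ from now on.

Then $M_k^\infty$ and $\widetilde M_k^\infty$ are connected, commutative and cocommutative graded Hopf algebras. Let $Q_k$ and $\widetilde Q_k$ be their spaces of indecomposables. By the Milnor--Moore theorem \cite{MM}, such a Hopf algebra is naturally the free graded-commutative algebra on its primitives, and these map isomorphically to the indecomposables. In characteristic zero, $\Sym$ commutes with homology, by the Eilenberg--Zilber theorem. Hence
\begin{equation}\label{eq:free}
\pi_\bullet M^\infty=\Sym(\pi_\bullet Q),\qquad\pi_\bullet\widetilde M^\infty=\Sym(\pi_\bullet\widetilde Q)
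\end{equation}
as Hopf algebras, where signs refer to the total degree. In particular $\pi_k\widetilde Q=0$ for $k>0$, and by \ref{H1} the space $\pi_0\widetilde Q$ has one basis element in each degree listed in \eqref{table}.

\subsection{Periodicity and the proof of Theorem~\ref{ThmA}}
Consider first the linear family over $\K$. Let $\mathfrak m_k$ be the kernel of the counit of $\widetilde M_k=\Sym(V_k)$. The identification $V_k\cong\mathfrak m_k/\mathfrak m_k^2$ makes $V$ a simplicial vector space. Its part of positive internal degree is $\widetilde Q$.

Exterior multiplication by the identity matrix commutes with inclusions of Levi subgroups. It is a derivation for block sum, and its image lies in $\mathfrak m$. So $\delta$ is a simplicial endomorphism of $V$. The same holds for $\tau$. Let $\Delta=\delta V$, and indicate internal degrees by superscripts. Call an integer $m\ge1$ \emph{admissible} if $\K=\C$ or $m$ is odd.

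\begin{lem}\label{lem:V}
We have $\pi_kV=0$ for $k>0$. The space $\pi_0V$ has a basis consisting of $\sigma$ and elements $e_m$ of degree $2m-1$, one for each admissible $m$, with $e_1=\delta\sigma$. Moreover $\tau e_m=\tau_me_m$, where $\tau_m=(-1)^m$ if $\K=\C$ and $\iota=\mathrm{id}$, and $\tau_m=-1$ otherwise.
\end{lem}

\begin{proof}
In positive internal degrees, the homology is given by \eqref{eq:free}. In degree zero, prefixing the diagonal subgroup to every chain is an extra degeneracy of the augmented simplicial algebra $O\to\R[\sigma]$. It is multiplicative and preserves the counit. So it passes to $\mathfrak m/\mathfrak m^2$, and $\pi_\bullet V^0=\R\sigma$. The element $\delta\sigma$ generates $\HH_1(\GL_1)$ and is detected by the trace, so it can be taken as $e_1$.

If $\K=\C$ and $\iota=\mathrm{id}$, then $\tau$ acts on $\fp$ by $Y\mapsto-Y^\top$. The primitive class dual to $e_m$ is a multiple of the alternation of $\tr(Y_1\cdots Y_{2m-1})$. Reversing $2m-1$ letters has sign $(-1)^{m-1}$, so $\tau_m=(-1)^m$. In the other cases $\tau=-1$ on $\fp$, and $e_m$ has odd degree.
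\end{proof}

\begin{lem}\label{lem:period}
The space $\pi_\bullet\Delta$ has a basis consisting of $e_1$ and elements
\[
f_{m,k}\in\pi_{k-1}\Delta^{2m+k-1}\qquad(m\ge2\text{ admissible},\ k\ge1).
\]
The $f_{m,k}$ map to zero in $\pi_\bullet V$, and $\tau f_{m,k}=(-1)^k\tau_mf_{m,k}$.
\end{lem}

\begin{proof}
By \eqref{eq:exact} there are exact sequences of simplicial vector spaces
\[
0\to\Delta^j\to V^j\xrightarrow{\ \delta\ }\Delta^{j+1}\to0 .
\]
As $\Delta^0=0$, the sequence for $j=0$ gives $\pi_\bullet\Delta^1=\R e_1$. This maps isomorphically to $\pi_\bullet V^1$, so $\pi_\bullet\Delta^2=0$.

Let $j\ge2$. The space $\pi_0\Delta^j$ is a quotient of $\pi_0V^{j-1}$, and one of $\pi_0V^{j-1}$ and $\pi_0V^j$ vanishes by parity. Hence $\pi_\bullet\Delta^j\to\pi_\bullet V^j$ is zero. The long exact sequence therefore yields
\[
\pi_0V^j\cong\pi_0\Delta^{j+1},\qquad\pi_{s+1}\Delta^{j+1}\cong\pi_s\Delta^j\quad(s\ge0).
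\]
Both isomorphisms anticommute with $\tau$, because $\delta$ does. Let $f_{m,1}$ correspond to $e_m$ under the first, and let $f_{m,k+1}$ correspond to $f_{m,k}$ under the second. Induction on $j$ shows that these elements form a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
For a linear family, Lemma~\ref{lem:formula} gives an exact sequence
\[
0\to\Delta\to\widetilde Q\to Q\to0 .
\]
By Lemmas~\ref{lem:V} and~\ref{lem:period}, $\pi_0Q=\pi_0\widetilde Q/\R e_1$. For $k\ge1$, the connecting map identifies $\pi_kQ$ with the span of the $f_{m,k}$. The class corresponding to $f_{m,k}$ has total degree $k+(2m+k-1)=2(m+k)-1$.

For a formed family, Lemma~\ref{lem:formula} gives in each simplicial degree an exact sequence
\[
0\to\Delta_\tau\to\widetilde Q\to Q\to0 .
\]
Its first map is induced by the inclusions of the Levi subgroups $\GL_r<G_r$. So it is simplicial, and it factors through the $\tau$-coinvariants of the positive degree part of $V$. Since $\tau e_1=-e_1$, the space $\pi_\bullet\Delta_\tau$ has as a basis the $f_{m,k}$ with $(-1)^k\tau_m=1$. By Lemma~\ref{lem:period}, these map to zero in $\pi_\bullet\widetilde Q$. Hence $\pi_0Q=\pi_0\widetilde Q$, and the higher homology of $Q$ has one basis element of total degree $2(m+k)-1$ for each of these pairs. By Lemma~\ref{lem:V}, the condition $(-1)^k\tau_m=1$ says that $m+k$ is even for complex bilinear forms and that $k$ is odd otherwise. Together with admissibility, this is the third column of \eqref{table}.

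In both cases $\pi_\bullet Q$ is finite-dimensional in each total degree. By Lemma~\ref{lem:limit} and \eqref{eq:free}, $\Hb^\bullet(G_\infty)$ is the free graded-commutative algebra on the dual of $\pi_\bullet Q$. Let the $x_i$ be dual to the basis of $\pi_0Q$, and let the $y_{m,k}$ be dual to the other basis elements. The comparison map is dual to the map obtained by applying $\Sym$ to $\pi_\bullet\widetilde Q\to\pi_\bullet Q$. The latter has image $\pi_0Q$, so the comparison map acts as stated. The range is Proposition~\ref{prop:range}.
\end{proof}

\subsection{Proof of Corollary~\ref{CorB}}
Let $\mathbf G$ be $\SL_n$ with $n\ge2$, or $\Sp_{2n}$, and let $S$ include the Archimedean places. By Monod's invariance theorem \cite{Monod-SS,Monod-Flat}, the restriction
\[
\Hb^q\big(\mathbf G(\R)^{r_1}\times\mathbf G(\C)^{r_2}\big)\to\Hb^q(\mathbf G(\mathcal O))
\]
is bijective for $q<2\sum_{v\in S}\operatorname{rank}_{F_v}\mathbf G$. This covers all $q<n$. The Levi complex of a product is the levelwise tensor product of those of the factors. So Theorem~\ref{ThmC} gives a K\"unneth formula, and (ii) follows from Theorem~\ref{ThmA} by counting pairs $(m,k)$.

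For (i) we must also compare $\SL_n$ with $\GL_n$. Over $\C$ they have the same quotient by the center, and hence the same bounded cohomology. Over $\R$, the group $\SL_n(\R)$ has the same bounded cohomology as $\GL_n^+(\R)=\SL_n(\R)\times\R_{>0}$.

Intersection with $\GL_n^+(\R)$ identifies the Levi posets and the Weyl groups of $\GL_n(\R)$ and $\GL_n^+(\R)$. Let $L=\prod_i\GL_{n_i}(\R)$. Then $\HH^\bullet(L\cap\GL_n^+(\R))$ is the sum of $\HH^\bullet(L)$ and the tensor product of the parts of $\HH^\bullet(\GL^+_{n_i}(\R))$ on which a reflection acts by $-1$. Such a part is zero if $n_i$ is odd. If $n_i$ is even, it consists of multiples of the Euler class, which has degree $n_i$. So the two Levi complexes differ by a direct summand in internal degrees $\ge n$. By Theorem~\ref{ThmC}, $\Hb^\bullet(\SL_n(\R))$ and $\Hb^\bullet(\GL_n(\R))$ agree in degrees less than $n$.

By Theorem~\ref{ThmA}, each complex place now contributes one generator of degree $2w-1$ for every $m$ with $2\le m\le w$, and each real place contributes one for every odd such $m$. This proves (i).\qed

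\end{document}
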